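\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbS}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\bfP}{\mathbf P}
\newcommand{\w}{\mathbf w}
\newcommand{\e}{\mathrm e}
\newcommand{\La}{\Lambda}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\sfA}{\mathsf A}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfQ}{\mathsf Q}
\newcommand{\sfU}{\mathsf U}
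\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calW}{\mathcal W}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\va}{\vec a}

\title[Sharp near-critical Ornstein--Zernike asymptotics]{Sharp near-critical Ornstein--Zernike asymptotics for the planar random-cluster model with $1\le q\le 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a complete asymptotic expansion for the two-point function of the subcritical random-cluster model on $\Z^2$. It holds uniformly up to the critical point, for every cluster-weight $1\le q\le 4$. D'Alimonte and Manolescu obtained the leading order up to multiplicative constants when $q<4$, and expected long clusters at $q=4$ to be much wider than the correlation length. We show that their width is at most of the order of the correlation length.

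The proof gives an exact renewal equation at the scale of the correlation length, with a uniform mass gap. It only uses crossing estimates at a macroscopic distance from the boundary, which is why it applies at $q=4$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

In the disordered phase of a short-range lattice model, correlations are expected to decay exponentially, with a polynomial correction that depends only on the dimension. This article studies that correction for the random-cluster model (or FK-percolation) on $\Z^2$, as the rate of exponential decay tends to zero. For the two-point function $G_p(x):=\phi_{p,q}[0\lra x]$, the Ornstein--Zernike (OZ) formula predicts the correction $\|x\|^{-1/2}$.

The prediction goes back to~\cite{OZ}, and its first proofs were perturbative~\cite{AK,PL}. The whole subcritical phase was then treated for the self-avoiding walk~\cite{CC,Iof}, Bernoulli percolation~\cite{CCC,CI}, the Ising model~\cite{CIV03} and the random-cluster model~\cite{CIV08}. The last of these analyses was recently used to prove that the correlation length is analytic in $p$~\cite{DG}. In all these works, the estimates degenerate as the parameter approaches its critical value.

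Formulas that remain valid up to the critical point are known for the massive random walk~\cite{MS} and for models in high dimension~\cite{LS}. The planar Ising model may be studied through its exact solution~\cite{Pal}. For the planar random-cluster model with $1\le q<4$, D'Alimonte and Manolescu~\cite[Theorem 1.1]{DM} proved that
\begin{equation}\label{eq:DM}
G_p(\lfloor n\vec v\rfloor)\asymp \pi_1(\xi_p(\vec v))^2\sqrt{\tfrac{\xi_p(\vec v)}{n}}\;\e^{-n/\xi_p(\vec v)},
\end{equation}
uniformly in $p<p_c$, in the unit vector $\vec v$ and in $n\ge \xi_p(\vec v)$. Here $\xi_p$ is the correlation length and $\pi_1$ is the critical one-arm probability.

This leaves two questions. The first is whether~\eqref{eq:DM}, which holds up to constants, comes from a true asymptotic formula with a uniform error term. The second concerns $q=4$, the remaining value for which the transition is continuous. The argument of~\cite{DM} relies on crossing estimates up to a boundary with adverse boundary conditions~\cite{DMT}, which are expected to fail at $q=4$. Its authors predicted that long clusters would then be much wider than the correlation length~\cite[Remark 1.3]{DM}.

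We answer both questions. For every $q\in[1,4]$, the two-point function has an expansion to all orders, uniformly in $p<p_c$, and long clusters have width at most of the order of the correlation length.

\subsection{Definition of the model}

We refer to~\cite{Gri} for background. A configuration $\omega$ on a finite subgraph $\Omega$ of $\Z^2$ declares each edge open or closed, and is identified with the graph of its open edges. Its connected components are called \emph{clusters}. Given a partition $\zeta$ of the boundary of $\Omega$, the random-cluster measure is
\[
\phi^\zeta_{\Omega,p,q}[\omega]\;\propto\;\big(\tfrac p{1-p}\big)^{o(\omega)}q^{k(\omega^\zeta)}.
\]
Here $o(\omega)$ counts the open edges, and $k(\omega^\zeta)$ counts the clusters once the vertices in each class of $\zeta$ are identified. The free and wired boundary conditions are denoted by $0$ and $1$.

We fix $q\in[1,4]$ and drop it from the notation. There is a unique infinite-volume measure $\phi_p$, and the critical point is $p_c=\sqrt q/(1+\sqrt q)$~\cite{BD,DST}. For $p<p_c$, the limit
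\[
\tau_p(x)=-\lim_{n\to\infty}\tfrac1n\log G_p(\lfloor nx\rfloor)
\]
is a norm on $\R^2$ with the symmetries of the lattice; $\lfloor y\rfloor$ denotes a vertex nearest to $y$. The \emph{correlation length} in the direction $\vec v\in\bbS^1$ is $\xi_p(\vec v)=1/\tau_p(\vec v)$, and the \emph{Wulff shape} is
\[
\calW_p=\{t\in\R^2:\ \langle t,x\rangle\le\tau_p(x)\text{ for all }x\in\R^2\}.
\]
Write $\La_n=\{-n,\dots,n\}^2$, $\La_n(x)=x+\La_n$ and $\pi_1(n)=\phi_{p_c}[0\lra\partial\La_n]$. The \emph{characteristic length} $L(p)$ is the smallest integer $n\ge1$ for which the $\phi_p$-probability of crossing $\La_n$ horizontally lies outside $[\delta_0,1-\delta_0]$, where $\delta_0$ is the small constant of~\cite{DCM}. It is comparable to $\xi_p(\vec v)$; see Theorem~\ref{thm:inputs}.

\subsection{Results}

As in~\cite{DM}, ``uniformly in $p<p_c$'' means uniformly in $p\in[\varepsilon,p_c)$, for an arbitrary fixed $\varepsilon>0$. The positive constants $c,C$, and those implied by $\les$, $\asymp$ and $O(\cdot)$, depend only on $q$ and $\varepsilon$ unless stated otherwise.

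\begin{Th}[Sharp OZ asymptotics, uniformly up to $p_c$]\label{thm:main}
Fix $q\in[1,4]$. For each $p<p_c$ there exist real-analytic functions $\Psi_{p,k}:\bbS^1\to\R$, $k\ge0$, such that for every $N\ge1$,
\begin{equation}\label{eq:main}
G_p(x)=\pi_1(L(p))^2\,\frac{\e^{-\tau_p(x)}}{\sqrt{\tau_p(x)}}\,
\bigg(\sum_{k=0}^{N-1}\frac{\Psi_{p,k}(x/\|x\|)}{\tau_p(x)^k}+O_N\big(\tau_p(x)^{-N}\big)\bigg),
\end{equation}
uniformly in $p<p_c$ and in $x\in\Z^2$ with $\tau_p(x)\ge1$. Moreover $\Psi_{p,0}\asymp1$. As a function of the angle, each $\Psi_{p,k}$ extends holomorphically to a strip of fixed width, on which it is bounded uniformly in $p$. Finally, \eqref{eq:DM} holds for all $q\in[1,4]$.
\end{Th}

The expansion comes from a formula whose error is exponentially small. In the language of field theory, it says that the one-particle mass shell is isolated, with a gap proportional to the mass.

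\begin{Th}[Uniform mass gap]\label{thm:shell}
Fix $q\in[1,4]$. There exist $\rho,c>0$ such that the following holds uniformly in $p<p_c$. The curve $\partial\calW_p$ is analytic, with curvature $\asymp L(p)$. For each $t\in\partial\calW_p$, there are holomorphic functions $t(\theta)\in\mathbb C^2$ and $Z(\theta)\in\mathbb C$ on $\{|\theta|<2\rho\}$ such that $t(0)=t$, $t(\theta)\in\partial\calW_p$ for real $\theta$, $\|t'(\theta)\|\asymp 1/L(p)$, $|Z(\theta)|\asymp\pi_1(L(p))^2$, and
\begin{equation}\label{eq:shell}
G_p(x)=\frac1{2\pi}\int_{-\rho}^{\rho}Z(i\vartheta)\,\e^{-\langle t(i\vartheta),x\rangle}\,d\vartheta+O\big(\pi_1(L(p))^2\,\e^{-(1+c)\langle t,x\rangle}\big)
\end{equation}
for all $x\in\Z^2$ with $1\le\tau_p(x)\le2\langle t,x\rangle$. The scalar product is extended bilinearly.
\end{Th}

We state two further consequences along a coordinate axis. Write $\sfC$ for the cluster of $0$.

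\begin{Th}\label{thm:axis}
Fix $q\in[1,4]$ and write $\xi=\xi_p((1,0))$. The following hold uniformly in $p<p_c$ and in the integer $n\ge\xi$.
\begin{itemize}
\item[(i)] There exists $Z_p\asymp L(p)\pi_1(L(p))^2$ such that $\sum_{k\in\Z}G_p((n,k))=Z_p\,\e^{-n/\xi}\big(1+O(\e^{-cn/\xi})\big)$.
\item[(ii)] For all integers $0\le i\le n$ and all $r\ge1$,
\[
\phi_p\big[\operatorname{diam}\big(\sfC\cap(\{i\}\times\Z)\big)\ge r\xi\;\big|\;0\lra(n,0)\big]\les\e^{-cr}.
\]
\end{itemize}
\end{Th}

At $q=4$, item (ii) rules out the widening predicted in~\cite[Remark 1.3]{DM}. That prediction was based on the expected failure of~\cite[Lemma 2.1]{DM}, which we neither use nor contradict.

\begin{Rem}
For $q\in\{2,3,4\}$, $G_p$ is the spin-spin correlation of the Potts model at inverse temperature $-\log(1-p)$, so the results apply throughout its high-temperature phase, away from infinite temperature. For $q=4$, one has $\pi_1(L)^2=L^{-1/4+o(1)}$ by~\cite{Chen}.
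\end{Rem}

\begin{Rem}
We do not prove that $L(p)\tau_p$ and $\Psi_{p,k}$ converge as $p\nearrow p_c$, nor that they become isotropic; see~\cite{MM} for a discussion of isotropy. We also do not determine the best constant $c$ in~\eqref{eq:shell}. For $q>4$, formula~\eqref{eq:DM} is not expected to hold uniformly~\cite[Remark 1.3]{DM}, and our proof breaks down at Lemma~\ref{lem:decay}.
\end{Rem}

\subsection{Overview of the proof}

Fix $t\in\partial\calW_p$, and slice the plane into slabs almost orthogonal to $t$, of thickness a large multiple of $L(p)$. Crossing one slab has an exponential cost that is known almost exactly, and crossing it with two distinct clusters costs much more. Together with a crude bound on the volume of the cluster and a maximal inequality, this shows that a long cluster has a positive density of \emph{gates}. At a gate, the cluster consists of a left half and a right half, each confined to a cone, and of a short \emph{link} between them.

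The total weight of the links between two given halves factorises up to constants. This is proved by first building open paths and then closing the cluster off at a macroscopic distance from them. No open path has to reach a free boundary and no dual path has to reach a wired one. The remaining interaction between distant pieces of the cluster is attractive and summable. With some auxiliary randomness, a positive proportion of the gates therefore become exact renewals, and Fourier analysis concludes.

Several ideas are borrowed. Extracting a mass gap from the cost of multiple crossings goes back to~\cite{CC,CCC}, and cutting at cone points to~\cite{Iof,CI,CIV08}. Replacing cone points by links of size $L(p)$, with a renewal of positive probability at each, is the idea of~\cite{DM}. Auxiliary randomness was used to obtain independent steps in~\cite{OV}, and the expansion of positive interactions is a classical device, used for instance in~\cite{DKS}. Our contribution is to implement these ideas without the sequential exploration of~\cite{DM}, and therefore without estimates up to the boundary.

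\section{Background on the random-cluster model}

From now on $p<p_c$ is omitted from the notation, and we write $L=L(p)$ and $\pi_L=\pi_1(L)$. For a subgraph $D$ of $\Z^2$ and $W\subset\R^2$, let $D[W]$ be the subgraph of $D$ induced by its vertices in $W$.

\subsection{Standard properties of the random-cluster model}

For a finite set of edges $F$, the measure $\phi[\,\cdot\mid\omega_F=\eta]$ satisfies the FKG inequality and is stochastically increasing in $\eta$ and in $p$. By the domain Markov property, once finitely many clusters have been revealed together with their closed boundary edges, the other edges have the same law as if all revealed edges were closed.

An \emph{animal} is a finite connected subgraph $D$ of $\Z^2$. Its \emph{weight} $\w(D)$ is the probability that it is a cluster of $\omega$. Closing the edges of $D$ shows that
\begin{equation}\label{eq:weight}
\w(D)=q^{1-\#V(D)}\big(\tfrac p{1-p}\big)^{\#E(D)}\,\phi[\text{all edges incident to $V(D)$ are closed}].
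\end{equation}

We use the following form of ratio mixing, in the spirit of~\cite{Ale}. For sets of edges $X$ and $Y$, we write $X\lra Y$ if an endpoint of an edge of $X$ is connected to an endpoint of an edge of $Y$.

\begin{Lemma}\label{lem:mix}
Let $X,Y$ be finite sets of edges with no common endpoint, and put $\delta=\phi[X\nlra Y\mid\omega_{X\cup Y}\equiv1]$. If the events $A$ and $B$ depend on $X$ and $Y$ respectively, then
\[
\delta^2\phi[A]\phi[B]\le\phi[A\cap B]\le\delta^{-2}\phi[A]\phi[B].
\]
\end{Lemma}

\begin{proof}
Fix $\zeta\in\{0,1\}^Y$ and set $f(\eta)=\phi[\omega_X=\eta\mid\omega_Y=\zeta]/\phi[\omega_X=\eta\mid\omega_Y\equiv0]$. It suffices to show that $\delta\le f\le\delta^{-1}$.

Pass from $0$ to $\zeta$ by opening one edge at a time. This writes $f(\eta)$, up to a constant factor, as a product of the odds that an edge of $Y$ is open given the other edges of $X\cup Y$. Hence $f$ is increasing.

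Under $\phi[\,\cdot\mid\omega_Y=\zeta]$, reveal the clusters of the endpoints of $Y$. If $X\nlra Y$, no edge of $X$ is revealed, and the conditional law of $\omega_X$ is dominated by $\phi[\,\cdot\mid\omega_Y\equiv0]$. Therefore
\begin{align*}
\phi[\omega_X\equiv0\mid\omega_Y=\zeta]&\ge\delta\,\phi[\omega_X\equiv0\mid\omega_Y\equiv0],\\
\delta\,\phi[\omega_X\equiv1\mid\omega_Y=\zeta]&\le\phi[\omega_X\equiv1,\,X\nlra Y\mid\omega_Y=\zeta]\le\phi[\omega_X\equiv1\mid\omega_Y\equiv0].
\end{align*}
That is, $f(0)\ge\delta$ and $f(1)\le\delta^{-1}$.
\end{proof}

\subsection{Near-critical theory}

The following statement collects all the near-critical input of the paper. Item (a) is from~\cite{DST}. Items (b), (c) and (d) are Theorems 2.1, 1.3 and 1.4 of~\cite{DCM}, due to Kesten~\cite{Kes} when $q=1$; we use them in the form given in~\cite[Section 2.2]{DM}.

\begin{Th}\label{thm:inputs}
Fix $q\in[1,4]$. Uniformly in $p<p_c$ and in the boundary conditions $\zeta$,
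\begin{itemize}
\item[(a)] $\phi^1_{\La_{2n}\setminus\La_n,\,p_c}[\La_n\nlra\partial\La_{2n}]\ges1$ for all $n\ge1$;
\item[(b)] $\phi^\zeta_{\La_{2n},p}[\text{there is an open circuit surrounding }\La_n]\ges1$ for $1\le n\le L$;
\item[(c)] $\tau(x)\asymp\|x\|/L$ for $x\in\R^2$;
\item[(d)] $\phi^\zeta_{\La_{2n},p}[0\lra\partial\La_n]\asymp\pi_1(n)$ for $1\le n\le L$.
\end{itemize}
\end{Th}

The usual gluing of circuits gives $\pi_1(2n)\asymp\pi_1(n)$, and $G(x)\asymp\pi_L^2$ when $\|x\|\asymp L$. If $\tau(y-x)\ge1$, then $x\lra y$ forces two arms in disjoint boxes of size comparable to $L$. Thus, by (d),
\begin{equation}\label{eq:arms}
\phi[\{x\lra y\}\cap A]\les\pi_L^2\,\phi[A]
\end{equation}
for any event $A$ depending on the edges outside $\La_{2L}(x)\cup\La_{2L}(y)$.

\begin{Lemma}\label{lem:apriori}
For all $x\in\Z^2$, $\phi[\La_L\lra\La_L(x)]\les\e^{-\tau(x)}$. If $\tau(x)\ge1$, then $G(x)\les\pi_L^2\,\e^{-\tau(x)}$.
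\end{Lemma}

\begin{proof}
By (c) and~\eqref{eq:arms}, we may assume $\|x\|\ge10L$. Suppose that each box $\La_L(kx)$, $0\le k\le n$, is surrounded by an open circuit in $\La_{2L}(kx)$, that consecutive boxes are connected, and that all edges of $\La_{2L}$ and $\La_{2L}(nx)$ are open. Then $0\lra nx$. By (b) and FKG, $G(nx)\ge c(p)\big(c\,\phi[\La_L\lra\La_L(x)]\big)^n$. Letting $n\to\infty$ gives the first bound. The second follows from the first and~\eqref{eq:arms}, by covering $\La_{2L}$ and $\La_{2L}(x)$ with a bounded number of translates of $\La_L$.
\end{proof}

The next lemma is our only tool for blocking open paths.

\begin{Lemma}\label{lem:decay}
Let $r\ge L$ and let $\Gamma\subset\R^2$ be covered by $N$ discs of radius $r$. Let $F$ be a finite set of edges and $\eta\in\{0,1\}^F$. Assume that every vertex within distance $r$ of $\Gamma$ that is incident to an open edge of $\eta$ has its four edges in $F$. Then
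\[
\phi\big[\Gamma\text{ meets an open path of diameter $\ge r$ with no edge in }F\;\big|\;\omega_F=\eta\big]\le CN\e^{-cr/L}.
\]
\end{Lemma}

\begin{proof}
We may assume that $r/L$ is large. Put $n=\lfloor r/20\rfloor$ and cover $\Gamma$ by $CN$ boxes $u+[-n,n]^2$ that meet it. A path as in the statement joins $\La_n(u)$ to $\partial\La_{2n}(u)$ for one of them. In $\La_{4n}(u)$, the open edges of $\eta$ share no endpoint with the edges outside $F$. With wired boundary conditions on this box, they may therefore be closed without changing the law of the latter edges. That law is thus dominated by $\phi^1_{\La_{4n}(u)}$.

It remains to bound $\phi^1_{\La_{4n}}[A]$ for $A=\{\La_n\lra\partial\La_{2n}\}$. By (a) and monotonicity in $p$,
\[
\phi^1_{\La_{4n}}[A]\les\phi^1_{\La_{4n}}[A,\ \La_{2n}\nlra\partial\La_{4n}]\le\phi[A],
\]
where the last inequality follows by revealing the cluster of $\partial\La_{4n}$. By Lemma~\ref{lem:apriori} and (c), $\phi[A]\les(n/L)^2\e^{-cn/L}$.
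\end{proof}

\section{Cutting the cluster into independent pieces}\label{sec:renewal}

Fix $t\in\partial\calW$, so that $\|t\|\asymp1/L$ by (c). Let $K$ be a large integer, $\va=\lfloor KL\,t/\|t\|\rfloor$, and let $\va^\perp$ be the rotation of $\va$ by $\pi/2$. Write
\[
x=s(x)\,\va+h(x)\,\va^\perp,\qquad|x|=\|x\|/\|\va\|.
\]
From now on, subsets of the plane are described in the coordinates $(s,h)$ and \emph{lengths are measured in units of $\|\va\|$}. Edges have length at most $2/K$, and the bound of Lemma~\ref{lem:decay} reads $CN\e^{-cKr}$. For some constant $C_1$,
\begin{equation}\label{eq:tilt}
m:=\langle t,\va\rangle\in[K/C_1,\,C_1K]\qquad\text{and}\qquad|\langle t,\va^\perp\rangle|\le C_1.
\end{equation}
In this section, $c$, $C$ and $C_1$ do not depend on $K$, while the constants in $\les$ and $\asymp$ may. None depends on $p$ or $t$.

Let $\bbL=12\Z\,\va+\Z\,\va^\perp\subset\Z^2$. The elements of $12\Z$ are called \emph{times}, and $s(z)$ is the time of $z\in\bbL$. The goal of the section is the following renewal equation.

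\begin{Th}\label{thm:renewal}
There exist $K$ and $\gamma>0$, independent of $p$ and $t$, and non-negative functions $\sfA$ on $\Z^2$, $\sfQ$ on $\bbL\cap\{s>0\}$ and $G^0$ on $\Z^2\times\Z^2$ such that, for all $x,y\in\Z^2$,
\begin{equation}\label{eq:renewal}
G(y-x)=G^0(x,y)+\sum_{z,z'\in\bbL}\sfA(z-x)\,\sfU(z'-z)\,\sfA(y-z'),\qquad\text{where }\sfU=\sum_{k\ge0}\sfQ^{*k}.
\end{equation}
They satisfy
\begin{gather}
\sfA(u)\les\pi_L\,\e^{-\langle t,u\rangle-\gamma|u|},\qquad\sfQ(u)\les\e^{-\langle t,u\rangle-\gamma|u|},\label{eq:tails}\\
G^0(x,y)\les\pi_L^2\,\e^{-\langle t,y-x\rangle-\gamma|y-x|}\quad\text{if }\tau(y-x)\ge1,\label{eq:tail0}\\
\sfA(6\va)\ges\pi_L,\qquad\sfQ(12\va)\ges1,\qquad\sfQ(12\va+\va^\perp)\ges1.\label{eq:lower}
\end{gather}
\end{Th}

The construction involves an integer $b\ge10$. It will be chosen in Proposition~\ref{prop:density}, independently of $K$. Throughout, $K$ is assumed to be large in terms of $b$.

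\subsection{Gates}

Define an hourglass and two rectangles by
\begin{gather*}
\calH=\{|s|\le5,\,|h|\le b\}\cup\{|s|>5,\,|h|\le3b|s|\},\\
B_1=\{|s|\le2,\,|h|\le b\},\qquad B_2=\{|s|\le3,\,|h|\le b+1\}.
\end{gather*}

\begin{Def}
The \emph{tips} of an animal $P\subset\{s\le-1\}$ are its vertices that have a neighbour of $\Z^2$ in $\{s>-1\}$. Such an animal is a \emph{left half} if it is contained in $\calH$, meets $\{s<-5\}$, has at least one tip, and all its tips are connected to each other in $P[s\ge-11]$. \emph{Right halves} and their tips are defined through the symmetry $x\mapsto-x$.

A \emph{link} between a left half $P$ and a right half $P'$ is a set $\lambda$ of edges in $B_2$ such that
\begin{itemize}
\item[(L1)] $P\cup\lambda\cup P'$ is connected;
\item[(L2)] no edge of $\lambda$ with both endpoints in $\{|s|\ge1\}$ meets $P\cup P'$;
\item[(L3)] $\lambda$ contains a path in $B_1$ from $P$ to $P'$.
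\end{itemize}
Halves and links \emph{at} $z\in\bbL$ are defined by translation. We call $z$ a \emph{gate} of an animal $D$ if $D=D^-\cup\lambda\cup D^+$ for a left half, a link and a right half at $z$.
\end{Def}

If $0$ is a gate of $D$, then $D^-$ is the only component of $D[s\le-1]$ that meets $\{s<-3\}$, and similarly for $D^+$. So the decomposition is unique and depends only on the time of the gate. An animal has at most $2b+1$ gates with a given time. Note also that the set of links between $P$ and $P'$ depends only on the vertices of $P\cup P'$ in $B_2$.

\begin{Lemma}[Locality]\label{lem:local}
Let $D=D^-\cup\lambda\cup D^+$ have a gate at $z$, and let $z'\in\bbL$ with $s(z')<s(z)$.
\begin{itemize}
\item[(i)] $D$ is a right half at $z'$ if and only if $D^-$ is.
\item[(ii)] $z'$ is a gate of $D$ if and only if it is a gate of $D^-$. In that case, the two decompositions at $z'$ have the same left half and the same link.
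\end{itemize}
The same holds with left and right exchanged.
\end{Lemma}

\begin{proof}
We may assume $z=0$, so that $j:=s(z')\le-12$. The animals $D$ and $D^-$ have the same vertices in $\{s<-3\}$.

(i) If $D$ is a right half at $z'$, its tips lie in $D^-$ and are connected in $D[s\le j+11]\subset D[s\le-1]$, hence in $D^-[s\le j+11]$. The other requirements on $D^-$ are immediate.

For the converse, only the inclusion $D\subset z'+\calH$ needs checking. Pick a vertex $v$ of $D^-$ with $-5\le s(v)\le-4$. Then $|h(v)|\le b$ and $|h(v)-h(z')|\le3b(s(v)-j)$. Any vertex $u$ of $\lambda\cup D^+$ has $s(u)\ge-3$ and $|h(u)|\le b+1+3b\max(s(u),0)$. Therefore $|h(u)-h(v)|\le3b(s(u)-s(v))$, and $u\in z'+\calH$.

(ii) Suppose that $D^-=P\cup\lambda'\cup Q$ has a gate at $z'$. By the mirror image of (i), $Q$ is a left half at $0$, and it has the same vertices as $D^-$ in $B_2$. So $E=Q\cup\lambda\cup D^+$ has a gate at $0$, and by (i) it is a right half at $z'$. Thus $D=P\cup\lambda'\cup E$ has a gate at $z'$.

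Conversely, suppose that $D=P\cup\lambda'\cup E$ has a gate at $z'$, and put $Q=E\cap D^-$. Then $D^-=P\cup\lambda'\cup Q$ and $E=Q\cup\lambda\cup D^+$. The tips of $D^-$ are connected in $D^-[s\ge-11]\subset D[s\ge j+1]$, hence in $Q$. A path in $E$ can leave and re-enter $D^-$ only at these tips, so $Q$ is connected. It is therefore a left half at $0$, and $0$ is a gate of $E$. By (i), $Q$ is a right half at $z'$, so $z'$ is a gate of $D^-$.
\end{proof}

Let $D$ be an animal and $I$ a set of consecutive times. Let $j_1<\dots<j_n$ be the times in $I$ at which $D$ has a gate, and put $j_0=-\infty$ and $j_{n+1}=+\infty$. Cutting repeatedly, we obtain
\begin{equation}\label{eq:pieces}
D=P_0\cup\lambda_1\cup P_1\cup\dots\cup\lambda_n\cup P_n,
\end{equation}
where $P_i$ is a component of $D[j_i+1\le s\le j_{i+1}-1]$. We call the $P_i$ the \emph{pieces} of $(D,I)$ and write $D_{uv}=P_u\cup\lambda_{u+1}\cup\dots\cup P_v$. By Lemma~\ref{lem:local}, the gates of $D$ at time $j_i$ are those of $D_{i-1,i}$.

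\subsection{Gluing at a gate}

We first show that open connections between given pieces can be closed off into links.

\begin{Lemma}\label{lem:seal}
Let $n\in\{1,2\}$, and let $z_i\in\bbL$, $1\le i\le n$, have increasing times $j_i$. Let $P_0,\dots,P_n$ be animals such that $P_{i-1}$ is a left half and $P_i$ a right half at $z_i$. Let $\calE$ be the event that each $P_i$ is a component of $\omega[j_i+1\le s\le j_{i+1}-1]$, and that $P_{i-1}$ is connected to $P_i$ in $z_i+B_1$ for each $i\geq 1$. Given $\calE$, with probability at least $1/2$, the cluster of $P_0$ is $P_0\cup\lambda_1\cup\dots\cup P_n$ for some links $\lambda_i$ at $z_i$.
\end{Lemma}

\begin{proof}
Reveal the edges that determine $\calE$: those of the rectangles $z_i+B_1$ and, in each slab, those incident to $P_i$. All tips lie in the rectangles. So, outside the rectangles, every endpoint of a revealed open edge has its four edges revealed.

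Apply Lemma~\ref{lem:decay} with $r=1/3$ to the boundaries of the rectangles $z_i+\{|s|\le\frac52,\,|h|\le b+\frac12\}$. With conditional probability at least $1-Cb\,\e^{-cK}\ge1/2$, no open path of unrevealed edges joins $z_i+B_1$ to the complement of $z_i+B_2$. Every edge of the cluster that is not in $\bigcup_i P_i$ is connected to a tip without using the edges of $\bigcup_iP_i$, so it then lies in some $z_i+B_2$. Properties (L1)--(L3) follow from the definition of $\calE$.
\end{proof}

For a left half $P$ and a right half $P'$ at $0$, set
\[
J(P,P')=\sum_{\lambda\text{ link}}\w(P\cup\lambda\cup P').
\]
Let $A^-(P)$ be the event that $P$ is a component of $\omega[s\le-1]$ and is connected to $\{s>-1/3\}$ in $B_1\cap\{s\le-1/4\}$. Define $A^+(P')$ symmetrically, and put $f^-(P)=\phi[A^-(P)]$ and $f^+(P')=\phi[A^+(P')]$. The translates of these quantities to $z\in\bbL$ are written $J_z$ and $f_z^\pm$.

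When we speak of crossings of a rectangle, open edges are viewed as segments and crossings as curves. By chaining the circuits given by (b), each rectangle considered below is crossed with probability $\ges1$, even conditionally on the edges at distance more than $1/10$ from it.

\begin{Prop}[Gluing]\label{prop:glue}
Uniformly in the halves $P$ and $P'$, we have $J(P,P')\asymp f^-(P)f^+(P')$.
\end{Prop}

\begin{proof}
The events $A^-=A^-(P)$ and $A^+=A^+(P')$ depend on finite sets of edges $X$ and $Y$, lying within distance $1/20$ of $\calH\cap\{s\le-1/4\}$ and $\calH\cap\{s\ge1/4\}$ respectively. A path from $X$ to $Y$ meets one of the segments $\{0\}\times[k,k+1]$, $k\in\Z$. This segment is at distance at least $c_b(1+|k|)$ from $X\cup Y$, where $c_b>0$ depends only on $b$. Summing Lemma~\ref{lem:decay} over $k$ shows that $\delta\ge1/2$ in Lemma~\ref{lem:mix}. Hence $\phi[A^-\cap A^+]\asymp f^-(P)f^+(P')$.

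If $P\cup\lambda\cup P'$ is a cluster, then $A^-\cap A^+$ occurs, by (L2) and (L3). This gives the upper bound.

For the lower bound, let $H$ be the event that $[-\frac23,-\frac13]\times[-b,b]$ and $[\frac13,\frac23]\times[-b,b]$ are crossed vertically and $[-\frac23,\frac23]\times[-1,1]$ is crossed horizontally. Condition on $P$ and $P'$ being components of $\omega[s\le-1]$ and $\omega[s\ge1]$. This fixes finitely many edges in $\{|s|\ge1\}$, and makes $A^-\cap A^+$ an increasing event. By FKG, $\phi[A^-\cap A^+\cap H]\ges\phi[A^-\cap A^+]$. On the event on the left, $P$ is connected to $P'$ in $B_1$. Lemma~\ref{lem:seal} then gives $J(P,P')\ge\frac12\phi[A^-\cap A^+\cap H]$.
\end{proof}

\subsection{Gates have positive density}

For $x,y\in\Z^2$, let $I(x,y)$ be the set of times $j$ with $s(x)+5<j<s(y)-5$. In the rest of this section, $\sfC$ is the cluster of $x$.

\begin{Prop}\label{prop:density}
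There exist $b$ and $c_0>0$ such that, for all large $K$ and all $x,y$ with $\tau(y-x)\ge1$,
\[
\phi\big[x\lra y,\ \sfC\text{ has gates at fewer than $c_0|y-x|$ times of }I(x,y)\big]\les\pi_L^2\,\e^{-\langle t,y-x\rangle-|y-x|}.
\]
\end{Prop}

\begin{proof}
Put $n=s(y)-s(x)$. A \emph{block} is a square $[i,i+1)\times[k,k+1)$ with $i,k\in\Z$. Let $\calA$ be the set of blocks containing a vertex of $\sfC$. It is connected when diagonal adjacency is allowed, so it has at most $\e^{CN}$ possible values of cardinality at most $N$. If $x\lra y$, then by~\eqref{eq:tilt}
\begin{equation}\label{eq:crude}
|y-x|\le2\,\#\calA\qquad\text{and}\qquad\langle t,y-x\rangle\le mn+C_1\#\calA.
\end{equation}

\medskip\noindent\textbf{Step 1: the volume is linear.}
Fix a possible value of $\calA$, of large cardinality $N$. It contains at least $N/25-8$ blocks at mutual distance at least $4$, and at distance at least $2$ from $x$ and $y$. Each of them meets an open path of diameter at least $1$ that stays within distance $3/2$ of it. Apply Lemma~\ref{lem:decay} to these blocks successively, use~\eqref{eq:arms}, and sum over the values of $\calA$. For large $K$ and all $N$, we obtain
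\[
\phi[x\lra y,\ \#\calA=N]\les\pi_L^2\,\e^{-c_1KN},
\]
with $c_1>0$ independent of $K$. Let $M=\max(1,4C_1/c_1)$. If $N\ge Mn$ and $K$ is large, then $mn+C_1N\le c_1KN/2$. So, by~\eqref{eq:crude},
\begin{equation}\label{eq:volume}
\phi[x\lra y,\ \#\calA\ge N]\les\pi_L^2\,\e^{-\langle t,y-x\rangle-2N}\qquad\text{for }N\ge\max(Mn,0).
\end{equation}
Taking $N=\max(Mn,|y-x|/2)$, we may assume from now on that $\#\calA<Mn$. In particular $|y-x|\le2Mn$. By Lemma~\ref{lem:apriori}, we may also assume that $n$ is large.

\medskip\noindent\textbf{Step 2: few slabs are crossed twice.}
A component of a graph restricted to a slab is called \emph{crossing} if it contains vertices adjacent in $\Z^2$ to each of the two half-planes that border the slab. Let $S_i=\{i\le s\le i+1\}$, and let $\calS$ be the set of integers $i$ with $s(x)+1\le i\le s(y)-2$. If $x\lra y$ and $i\in\calS$, then $\sfC[S_i]$ has a crossing component. Call $i\in\calS$ \emph{good} if it has exactly one, and \emph{bad} otherwise. We claim that
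\begin{equation}\label{eq:bad}
\phi\big[x\lra y,\ \#\calA<Mn,\ \text{at least $n/3000$ indices are bad}\big]\les\pi_L^2\,\e^{-\langle t,y-x\rangle-|y-x|}.
\end{equation}

Fix a possible value of $\calA$. Let $U_i$ be the union of its blocks in $[i,i+1)\times\R$, and let $N_i$ be their number. Put $S_i'=\{i+K^{-1/2}\le s\le i+1-K^{-1/2}\}$. Let $X_i$ (resp.\ $Y_i$) be the event that $\omega[S_i']$ has at least one (resp.\ two) crossing components contained in $U_i$. If $x\lra y$ and $\calA$ takes the given value, then $X_i$ occurs for all $i\in\calS$, and $Y_i$ occurs for all bad $i$. Both events depend on the set $F_i$ of edges in $S'_i$ with an endpoint in $U_i$.

On $X_i$, two boxes $\La_L(u)$ and $\La_L(v)$ on the left and right sides of $S_i'$ are connected, with $|h(v)-h(u)|\le N_i+1$. The points $u$ and $v$ may be taken in fixed sets of size $CKN_i$. By~\eqref{eq:tilt}, $\tau(v-u)\ge\langle t,v-u\rangle\ge m-C\sqrt K-CN_i$. Lemma~\ref{lem:apriori} gives
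\[
\phi[X_i]\le\e^{-m+C\sqrt K+CN_i}.
\]

Let $\phi_i$ be $\phi$ conditioned on an arbitrary state of $F_i'=\bigcup_{i'\in\calS\setminus\{i\}}F_{i'}$. The sets $F_i$ and $F_i'$ are at distance at least $2K^{-1/2}$. A path between them meets the set of points at distance $\frac12K^{-1/2}$ from $F_i$. Split this set into $N_i$ parts, each covered by $CK$ discs of radius $r=\frac14K^{-1/2}$. For each part, the bound of Lemma~\ref{lem:decay} is $CK\e^{-c\sqrt K}\le1/2$. By FKG, Lemma~\ref{lem:mix} applies to $F_i$ and $F_i'$ with $\delta\ge2^{-N_i}$, so that
\[
\phi_i[X_i]\le\e^{-m+C\sqrt K+CN_i}.
\]

Under $\phi_i$, reveal the components in $\omega[S_i']$ of the vertices of $U_i\cap S_i'$ one at a time, and stop at the first crossing component contained in $U_i$. A second such component consists of unrevealed edges and meets $U_i\cap\{s=i+\frac12\}$. Lemma~\ref{lem:decay} applies to this set with $r=1/4$, and yields
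\[
\phi_i[Y_i]\le CN_i\,\e^{-cK}\phi_i[X_i].
\]

Multiply these estimates over $i\in\calS$ and use~\eqref{eq:arms}. Then sum over the values of $\calA$ and over the at most $2^n$ sets of bad indices. Since $n-4\le\#\calS\le n$, the left-hand side of~\eqref{eq:bad} is
\[
\les\pi_L^2\exp\big(-mn+C\sqrt K\,n+CMn-cKn/3000\big).
\]
As $M$ does not depend on $K$, this and~\eqref{eq:crude} prove~\eqref{eq:bad} for large $K$.

\medskip\noindent\textbf{Step 3: finding gates.}
Assume that $x\lra y$, that $\#\calA<Mn$, and that fewer than $n/3000$ indices are bad. For $i\in\Z$, set $\beta_i=N_i/M+3000\cdot\mathbf 1_{i\text{ is bad}}$, so that $\sum_i\beta_i\le2n$. Call $j\in\Z$ \emph{regular} if
\[
\sum_{i=j-\ell}^{j+\ell-1}\beta_i\le600\,\ell\qquad\text{for all }\ell\ge1.
\]
The other integers are covered by intervals on which $\beta$ has average larger than $300$, and a minimal such cover has multiplicity at most $2$. There are thus at most $4n/300$ of them. Hence at least $n/100$ times in the middle third of $[s(x),s(y)]$ are regular. We show that $\sfC$ has a gate at each such time $j$, which concludes the proof with $c_0=1/(200M)$.

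The window $[j-\ell,j+\ell-1]$ contains at most $\ell/5$ bad indices, and its slabs contain at most $600M\ell$ blocks of $\calA$. Let $d\ge1$ be an integer, and let $u,v$ be vertices of $\sfC$ in $\{|s-j|<d\}$. Suppose first that $2d\le n/3-2$. Then each of $[j-2d,j-d-1]$ and $[j+d,j+2d-1]$ contains a good index. A path from $u$ to $v$ that goes beyond one of the two corresponding slabs crosses it on the way out and on the way back. The excursion may be replaced by a path in the unique crossing component. So $u$ and $v$ are connected in $\sfC[|s-j|\le2d]$, and
\[
|h(u)-h(v)|\le600M(2d+1)\le1800Md.
\]
If $2d>n/3-2$, the last bound still holds, since $|h(u)-h(v)|\le Mn\le12Md$.

Fix $v\in\sfC$ with $|s(v)-j|<1$, and let $z\in\bbL$ be a point of time $j$ nearest to $v$. Every $u\in\sfC$ satisfies $|h(u)-h(z)|\le2000M(|s(u)-j|+1)$. With $b=\lceil12000M\rceil$, this gives $\sfC\subset z+\calH$.

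Taking $\ell=2$ shows that $j-2$ and $j+1$ are good. Let $D^-$ be the component of $\sfC[s\le j-1]$ that contains the crossing component of $S_{j-2}$. It contains every vertex of $\sfC$ with $s<j-2$, as one sees by following a path from that vertex to $y$. Each of its tips is connected to $x$ in $D^-$, and so lies in the crossing component of $S_{j-2}$. Hence $D^-$ is a left half at $z$. Define the right half $D^+$ in the same way. The remaining edges of $\sfC$ lie in $z+B_1$ and form a link.
\end{proof}

\subsection{From gates to renewals}

Fix $(D,I)$ with the decomposition~\eqref{eq:pieces}. For $0\le u$ and $u+2\le v\le n$, define
\[
\varrho_{uv}=\frac{\w(D_{u,v-1})\,\w(D_{u+1,v})}{\w(D_{uv})\,\w(D_{u+1,v-1})}.
\]

\begin{Lemma}\label{lem:bonds}
We have $0\le1-\varrho_{uv}\le100^{-(v-u-1)}$.
\end{Lemma}

\begin{proof}
Let $\calX$ and $\calY$ be the vertex sets of $P_u\cup\lambda_{u+1}$ and $\lambda_v\cup P_v$. Write $\mathrm{Cl}(\calX)$ for the event that all edges incident to $\calX$ are closed, and let $\mu=\phi[\,\cdot\mid\mathrm{Cl}(V(D_{u+1,v-1}))]$. The graphs $D_{u,v-1}$ and $D_{u+1,v}$ have union $D_{uv}$ and intersection $D_{u+1,v-1}$. So, by~\eqref{eq:weight},
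\[
\varrho_{uv}=\frac{\mu[\mathrm{Cl}(\calX)]}{\mu[\mathrm{Cl}(\calX)\mid\mathrm{Cl}(\calY)]},
\]
which is at most $1$ by FKG. Revealing the clusters of the vertices of $\calY$ shows that $\mu[\mathrm{Cl}(\calX)]\ge\mu[\calX\nlra\calY]\,\mu[\mathrm{Cl}(\calX)\mid\mathrm{Cl}(\calY)]$. Thus $1-\varrho_{uv}\le\mu[\calX\lra\calY]\le\phi[\calX\lra\calY]$.

Put $d=v-u-1$. For $i\ge0$, the part of $\calX$ on which $j_{u+1}+3-s\in[i,i+1)$ is covered by $Cb(i+1)$ unit discs, and is at distance at least $6d+i$ from $\calY$. By Lemma~\ref{lem:decay},
\[
\phi[\calX\lra\calY]\le\sum_{i\ge0}Cb(i+1)\,\e^{-cK(6d+i)}\le100^{-d}.\qedhere
\]
\end{proof}

We now decorate $(D,I)$ with the following independent random choices.
\begin{itemize}
\item Each pair $(u,v)$ as above is declared a \emph{bond} with probability $1-\varrho_{uv}$. A bond \emph{covers} the times $j_{u+1},\dots,j_v$.
\item At each time $j_i$, at most one gate is \emph{selected}. The gate $z$ is selected with probability
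\[
\chi_z=\kappa\,f_z^-(P_{i-1})f_z^+(P_i)/J_z(P_{i-1},P_i).
\]
\end{itemize}
By Proposition~\ref{prop:glue}, we may fix the constant $\kappa>0$ so that $1\les\chi_z\le1/(2b+1)$. A \emph{renewal} is a selected gate whose time is not covered. Write $\calR$ for the set of renewals and $\bfP_{D,I}$ for its law.

Let $z\in\bbL$ have its time in $I$, and let $I^-$ and $I^+$ be the times of $I$ strictly before and after it. For halves $D^\pm$ at $z$, let $P^-$ be the last piece of $(D^-,I^-)$ and $P^+$ the first piece of $(D^+,I^+)$. These are halves at $z$ by Lemma~\ref{lem:local}, and we set
\[
g_z^\pm(D^\pm)=\sqrt\kappa\,f_z^\pm(P^\pm)/\w(P^\pm).
\]

\begin{Prop}[Exact factorisation]\label{prop:factor}
Let $T^\pm\subset\bbL$ be sets of points with times in $I^\pm$. Summing over the links $\lambda$ at $z$, with $D=D^-\cup\lambda\cup D^+$, we have
\[
\sum_\lambda\w(D)\,\bfP_{D,I}\big[\calR=T^-\cup\{z\}\cup T^+\big]=\prod_{\pm}\w(D^\pm)\,g_z^\pm(D^\pm)\,\bfP_{D^\pm,I^\pm}[\calR=T^\pm].
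\]
\end{Prop}

\begin{proof}
Fix $\lambda$, and let $i$ be such that $s(z)=j_i$ in~\eqref{eq:pieces}. The probability that $j_i$ is not covered is the telescopic product
\[
\prod_{u<i\le v,\ v-u\ge2}\varrho_{uv}=\frac{\w(D^-)\,\w(D^+)}{\w(D)}\cdot\frac{\w(P^-\cup\lambda\cup P^+)}{\w(P^-)\,\w(P^+)}.
\]
By Lemma~\ref{lem:local}, the gates and pieces on either side of $z$ are those of $(D^\pm,I^\pm)$. So are the probabilities of the other bonds and selections. The term of index $\lambda$ is therefore
\[
\chi_z\,\w(P^-\cup\lambda\cup P^+)\prod_\pm\frac{\w(D^\pm)}{\w(P^\pm)}\,\bfP_{D^\pm,I^\pm}[\calR=T^\pm].
\]
The links between $D^-$ and $D^+$ are exactly those between $P^-$ and $P^+$. Summing over them turns the first two factors into $\kappa f_z^-(P^-)f_z^+(P^+)$. If there is no link, both sides vanish by Proposition~\ref{prop:glue}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:renewal}}

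Fix $b$ as in Proposition~\ref{prop:density}, and then $K$ large. Given $x$ and $y$, sample $\omega$ under $\phi$ and, if $x\lra y$, sample $\calR$ under $\bfP_{\sfC,I(x,y)}$. Write $\PP$ for the joint law.

\medskip\noindent\textbf{The renewal equation.}
Put $G^0(x,y)=\PP[x\lra y,\ \calR=\emptyset]$. For $z\in\bbL$ with $s(z)>s(x)+5$, set
\[
\sfA(z-x)=\sum_{D}\w(D)\,g_z^-(D)\,\bfP_{D,I}[\calR=\emptyset].
\]
Here $D$ ranges over the left halves at $z$ that contain $x$, and $I$ is the set of times strictly between $s(x)+5$ and $s(z)$. By invariance under $\bbL$, the sum depends only on $z-x$. Put $\sfA(u)=0$ if $s(u)\le5$. By the symmetry $x\mapsto-x$, the analogous sum over the right halves at $z$ that contain $y$ equals $\sfA(y-z)$.

For $z,z'\in\bbL$ with $s(z)<s(z')$, set
\[
\sfQ(z'-z)=\sum_D\w(D)\,g_z^+(D)\,g_{z'}^-(D)\,\bfP_{D,I}[\calR=\emptyset].
\]
Now $D$ ranges over the animals that are both a right half at $z$ and a left half at $z'$, and $I$ is the set of times strictly between $s(z)$ and $s(z')$.

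Let $z_1,\dots,z_k\in\bbL$ have increasing times, and apply Proposition~\ref{prop:factor} at each of them in turn. When an animal $D$ is cut at $z_{i+1}$, Lemma~\ref{lem:local} shows that being a right half at $z_i$, and the value of $g^+_{z_i}$, pass from $D$ to $D^-$ and back. We obtain
\begin{equation}\label{eq:product}
\PP\big[x\lra y,\ \calR=\{z_1,\dots,z_k\}\big]=\sfA(z_1-x)\prod_{i=1}^{k-1}\sfQ(z_{i+1}-z_i)\,\sfA(y-z_k).
\end{equation}
Summing over $k$ and $z_1,\dots,z_k$ gives~\eqref{eq:renewal}.

\medskip\noindent\textbf{The mass gap.}
Suppose that $\sfC$ has gates at $n$ times of $I(x,y)$. The number $W$ of these that are covered is at most the sum of $v-u$ over the bonds. By Lemma~\ref{lem:bonds}, the conditional expectation of $\e^W$ is at most $\exp(n\sum_{d\ge2}100^{1-d}\e^d)\le\e^{n/4}$. Hence $W\le n/2$, except with conditional probability $\e^{-n/4}$. Each uncovered time independently carries a renewal with probability $\ges1$. Together with Proposition~\ref{prop:density} and Lemma~\ref{lem:apriori}, this yields $\gamma>0$ such that
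\begin{equation}\label{eq:gap}
\PP[x\lra y,\ \#\calR\le2]\les\pi_L^2\,\e^{-\langle t,y-x\rangle-\gamma|y-x|}\qquad\text{if }\tau(y-x)\ge1.
\end{equation}
In particular, \eqref{eq:tail0} holds.

\medskip\noindent\textbf{The lower bounds.}
Let $z_1=0$. Take either $n=1$, or $n=2$ and $z_2\in\{12\va,\,12\va+\va^\perp\}$. Put $x=-6\va$ and $y=z_n+6\va$, so that $I(x,y)$ consists of the times $j_i=s(z_i)$. We claim that
\begin{equation}\label{eq:explicit}
\PP\big[x\lra y,\ \calR=\{z_1,\dots,z_n\}\big]\ges\pi_L^2.
\end{equation}

Let $T=[s(x)-1,s(y)+1]\times[-2,2]$. Consider the event that $x\lra y$ in $T$, and that the rectangles $[j_i-\frac74,j_i-\frac54]\times[-2,2]$ and $[j_i+\frac54,j_i+\frac74]\times[-2,2]$ are all crossed vertically. By (b), (d) and FKG, it has probability $\ges\pi_L^2$. Given the edges that meet $T$, Lemma~\ref{lem:decay} shows that with probability at least $1/2$ no open path joins $T$ to a point at distance $1$ from $T$.

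Suppose that all of this occurs, and choose one vertical crossing of each rectangle. The path from $x$ to $y$ shows that the chosen crossings in the slab $\{j_i+1\le s\le j_{i+1}-1\}$ belong to a single component $P_i$ of $\omega$ in that slab, with $x\in P_0$ and $y\in P_n$. It also shows that $P_{i-1}$ is connected to $P_i$ in $z_i+B_1$. The animals $P_{i-1}$ and $P_i$ lie in $\{|h|\le3,\,|s-j_i|\le11\}$, so they are halves at $z_i$.

Thus the probabilities of the events $\calE$ of Lemma~\ref{lem:seal}, over all choices of $P_0\ni x,\dots,P_n\ni y$, sum to $\ges\pi_L^2$. The conclusions of that lemma for different choices are disjoint events, and by Lemma~\ref{lem:local} each makes all the $z_i$ gates of $\sfC$. Conditionally on this, the $z_i$ are all selected and there is no bond with probability $\ges1$. This proves~\eqref{eq:explicit}.

By~\eqref{eq:product}, \eqref{eq:gap} and~\eqref{eq:explicit} with $n=1$, we have $\sfA(6\va)^2\asymp\pi_L^2$. The case $n=2$ then gives the rest of~\eqref{eq:lower}. Finally, by~\eqref{eq:product}, both $\sfA(u)\sfA(6\va)$ and $\sfA(6\va)^2\sfQ(u)$ are either zero or bounded by a probability of the form~\eqref{eq:gap}. This gives~\eqref{eq:tails}. \qed

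\section{Local limit analysis of the renewal equation}

The constant $K$ is now fixed, and all constants may depend on it. We keep the notation of Section~\ref{sec:renewal}. For $z=12j\,\va+k\,\va^\perp$, put $\nu(j,k)=\sfQ(z)\e^{\langle t,z\rangle}$ and $U(j,k)=\sfU(z)\e^{\langle t,z\rangle}$. For $\sigma,\theta\in\mathbb C$, define $t[\sigma,\theta]\in\mathbb C^2$ by
\[
\langle t[\sigma,\theta],u\rangle=\langle t,u\rangle+\tfrac{\sigma}{12}s(u)+\theta\,h(u),
\]
and set
\[
\hat\nu(\sigma,\theta)=\sum_{j,k}\nu(j,k)\,\e^{\sigma j+\theta k},\qquad\alpha_x(\sigma,\theta)=\sum_{z\in\bbL}\sfA(z-x)\,\e^{\langle t[\sigma,\theta],z-x\rangle}.
\]
By~\eqref{eq:tails}, $\hat\nu$ and $\alpha_x/\pi_L$ are holomorphic and uniformly bounded for $|\Re\sigma|,|\Re\theta|\le\gamma/4$. Note that $\alpha_x$ depends only on $x$ modulo $\bbL$.

\subsection{The Wulff shape and the amplitude}

For small real $\sigma$ and $\theta$, \eqref{eq:renewal} and~\eqref{eq:tail0} give
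\begin{equation}\label{eq:laplace}
\sum_{y'\in y+\bbL}G(y'-x)\,\e^{\langle t[\sigma,\theta],y'-x\rangle}=O(1)+\alpha_x(\sigma,\theta)\,\alpha_{-y}(\sigma,\theta)\sum_{k\ge0}\hat\nu(\sigma,\theta)^k.
\end{equation}
The series $\sum_yG(y)\e^{\langle t',y\rangle}$ converges if $t'$ is interior to $\calW$, and diverges if $t'\notin\calW$. Since $\alpha_{-6\va}>0$, it follows that $\hat\nu<1$ when $t[\sigma,\theta]$ is interior to $\calW$, and $\hat\nu\ge1$ when it is outside $\calW$. As $\hat\nu$ is continuous and strictly increasing in $\sigma$, the equation $\hat\nu=1$ describes $\partial\calW$ near $t$.

In particular, $\nu$ is a probability measure on $\{j\ge1\}\times\Z$. It has uniform exponential tails, and $\nu(1,0),\nu(1,1)\ges1$ by~\eqref{eq:lower}.

We have $\partial_\sigma\hat\nu(0,0)\ge1$. By the implicit function theorem, there are constants $\rho_0,\rho_1>0$ and a holomorphic function $\sigma(\theta)$, with $\sigma(0)=0$, such that
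\[
|1-\hat\nu(\sigma,\theta)|\asymp|\sigma-\sigma(\theta)|\qquad\text{for }|\sigma|\le\rho_1,\ |\theta|\le\rho_0.
\]
Differentiating $\hat\nu(\sigma(\theta),\theta)=1$ gives $\sigma'(0)=O(1)$ and
\begin{equation}\label{eq:curv}
-\sigma''(0)=\frac{\sum_{j,k}\nu(j,k)\,(k+\sigma'(0)j)^2}{\sum_{j,k}\nu(j,k)\,j}\asymp1,
\end{equation}
where the lower bound comes from the atoms $(1,0)$ and $(1,1)$. Put $t(\theta)=t[\sigma(\theta),\theta]$. For real $\theta$, this is an analytic parametrisation of $\partial\calW$ near $t$. By~\eqref{eq:curv}, the curvature at $t$ is $\asymp\|\va\|\asymp L$.

The coarse lattice $\bbL$ leaves no trace in the amplitude, as the next lemma shows.

\begin{Lemma}\label{lem:amplitude}
The function $\alpha(\theta):=\alpha_x(\sigma(\theta),\theta)$ does not depend on $x$, and $\alpha(0)\asymp\pi_L$.
\end{Lemma}

\begin{proof}
By analyticity, it suffices to consider real $\theta$. Multiply~\eqref{eq:laplace} by $1-\hat\nu$ and let $\sigma\nearrow\sigma(\theta)$. The left-hand side depends only on $y-x$. So, at the point $(\sigma(\theta),\theta)$, the product $\alpha_x\alpha_{x'}$ depends only on $x+x'$. Let $x_0$ maximise $\alpha_x$ over the finite group $\Z^2/\bbL$. Then $\alpha_x\alpha_{2x_0-x}=\alpha_{x_0}^2>0$ for all $x$, which forces $\alpha_x=\alpha_{x_0}$. The estimate on $\alpha(0)$ follows from~\eqref{eq:tails} and~\eqref{eq:lower}.
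\end{proof}

Define $\mathrm m(\theta)=\partial_\sigma\hat\nu(\sigma(\theta),\theta)$ and $Z(\theta)=\alpha(\theta)^2/\mathrm m(\theta)$. Then $|Z|\asymp\pi_L^2$ on a disc of fixed radius around $0$.

\subsection{Proof of Theorem~\ref{thm:shell}}

Only~\eqref{eq:shell} remains to be proved. For real $\vartheta$, let $\hat U_j(\vartheta)=\sum_kU(j,k)\e^{ik\vartheta}$, so that
\[
\sum_{j\ge0}\hat U_j(\vartheta)\,\e^{\sigma j}=\frac1{1-\hat\nu(\sigma,i\vartheta)}\qquad\text{for }\Re\sigma<0.
\]
The two atoms of $\nu$ give
\begin{equation}\label{eq:aperiodic}
\Re\big(1-\hat\nu(i\varsigma,i\vartheta)\big)\ges(1-\cos\varsigma)+(1-\cos(\varsigma+\vartheta))\ges\varsigma^2+\vartheta^2\qquad\text{on }[-\pi,\pi]^2.
\end{equation}
We may thus choose $0<\varepsilon_1\le\min(\gamma/4,\rho_1/2)$ so that $|1-\hat\nu(\sigma,i\vartheta)|\ges1$ whenever $|\Re\sigma|\le\varepsilon_1$ and $\rho_1/2\le|\Im\sigma|\le\pi$. Then choose $\rho\le\rho_0/2$ so small that, on $\{|\theta|\le2\rho\}$,
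\[
|\sigma(\theta)|\le\varepsilon_1/2,\qquad|\sigma''(\theta)/\sigma''(0)-1|\le1/10\qquad\text{and}\qquad|Z(\theta)|\asymp\pi_L^2.
\]

For $|\vartheta|\le\rho$, the function
\[
\sigma\longmapsto\frac1{1-\hat\nu(\sigma,i\vartheta)}-\frac1{\mathrm m(i\vartheta)\,(1-\e^{\sigma-\sigma(i\vartheta)})}
\]
is holomorphic on $\{\Re\sigma\le\varepsilon_1\}$, since the two poles cancel. It is uniformly bounded on $\{\Re\sigma=\varepsilon_1\}$. Cauchy's estimate in the variable $\e^\sigma$ gives
\begin{equation}\label{eq:Uhat}
\hat U_j(\vartheta)=\e^{-j\sigma(i\vartheta)}/\mathrm m(i\vartheta)+O(\e^{-\varepsilon_1j})\qquad\text{for }j\ge0.
\end{equation}
For $\rho\le|\vartheta|\le\pi$, \eqref{eq:aperiodic} shows that $|1-\hat\nu(\cdot,i\vartheta)|\ges1$ on a thinner strip, so that $\hat U_j(\vartheta)=O(\e^{-cj})$ for some $0<c\le\varepsilon_1$. By Fourier inversion,
\begin{equation}\label{eq:U}
U(j,k)=\frac1{2\pi}\int_{-\rho}^\rho\frac{\e^{-j\sigma(i\vartheta)-ik\vartheta}}{\mathrm m(i\vartheta)}\,d\vartheta+
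\begin{cases}O(\e^{-cj})&\text{if }j\ge0,\\ O(\e^{\varepsilon_1|j|})&\text{if }j<0.\end{cases}
\end{equation}
The second case holds because $U(j,k)=0$ and $|\sigma(i\vartheta)|\le\varepsilon_1$.

Let $1\le\tau(x)\le2\langle t,x\rangle$. By (c) and~\eqref{eq:tilt}, and since $K$ is large, $s(x)\asymp|x|\asymp\langle t,x\rangle$. Insert~\eqref{eq:U} in the formula~\eqref{eq:renewal} for the points $0$ and $x$, multiplied by $\e^{\langle t,x\rangle}$. By Lemma~\ref{lem:amplitude}, summing the integrals over $z$ and $z'$ gives $\e^{\langle t,x\rangle}$ times the integral in~\eqref{eq:shell}.

For the errors, write $\ell=|z|+|x-z'|$ and $12j=s(z'-z)\ge s(x)-\ell$. In both cases of~\eqref{eq:U}, the error is $O(\e^{-cs(x)/12+\varepsilon_1\ell/12})$. By~\eqref{eq:tails}, it comes with a weight $O(\pi_L^2\e^{-\gamma\ell})$. The errors therefore sum to $O(\pi_L^2\e^{-cs(x)/12})$. The term $G^0$ is bounded by~\eqref{eq:tail0}, and~\eqref{eq:shell} follows. \qed

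\subsection{Proof of Theorem~\ref{thm:main}}

Fix $\vec v_0\in\bbS^1$, and choose $t\in\partial\calW$ with $\langle t,\vec v_0\rangle=\tau(\vec v_0)$. Then $\vec v_0$ is the outer normal to $\calW$ at $t$, so $s(\vec v_0)>0$ and $\sigma'(0)=-12h(\vec v_0)/s(\vec v_0)$. For $\vec v$ close to $\vec v_0$, let $\theta_{\vec v}$ be the solution near $0$ of
\[
\sigma'(\theta_{\vec v})=-12\,h(\vec v)/s(\vec v).
\]
By~\eqref{eq:curv}, $\theta_{\vec v}$ is a holomorphic function of the angle of $\vec v$, in a complex neighbourhood of fixed size.

For real $\vec v$, the vector $\vec v$ is the outer normal at $t(\theta_{\vec v})$, so $\tau(\vec v)=\langle t(\theta_{\vec v}),\vec v\rangle$. For $x=\|x\|\vec v$, we get $\langle t(\theta),x\rangle=\tau(x)(1+\psi_{\vec v}(\theta))$, where
\[
\psi_{\vec v}(\theta)=\frac{s(\vec v)}{12\,\tau(\vec v)}\Big(\sigma(\theta)-\sigma(\theta_{\vec v})-\sigma'(\theta_{\vec v})(\theta-\theta_{\vec v})\Big)\qquad\text{and}\qquad\frac{s(\vec v)}{\tau(\vec v)}\asymp1.
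\]
Shrink the neighbourhood of $\vec v_0$, by a fixed factor, so that $|\theta_{\vec v}|\le\rho/10$ and $|\psi_{\vec v}(0)|$ is small compared with the constant $c$ of~\eqref{eq:shell}. The error in~\eqref{eq:shell} is then $O(\pi_L^2\e^{-(1+c')\tau(x)})$ for some $c'>0$.

Move the contour in~\eqref{eq:shell} from $i[-\rho,\rho]$ to $\theta_{\vec v}+i[-\rho,\rho]$. By~\eqref{eq:curv} and the choice of $\rho$, we have $\Re\psi_{\vec v}\ges1$ on the two connecting segments, and $\Re\psi_{\vec v}(\theta_{\vec v}+i\vartheta)\asymp\vartheta^2$ on the new contour. After decreasing $c'$,
\[
G(x)=\frac{\e^{-\tau(x)}}{2\pi}\int_{-\rho}^\rho Z(\theta_{\vec v}+i\vartheta)\,\e^{-\tau(x)\psi_{\vec v}(\theta_{\vec v}+i\vartheta)}\,d\vartheta+O\big(\pi_L^2\,\e^{-(1+c')\tau(x)}\big).
\]

Laplace's method now gives~\eqref{eq:main} for $\vec v$ near $\vec v_0$. The remainders are uniform because $Z/\pi_L^2$ and $\psi_{\vec v}$ are uniformly bounded holomorphic functions on a fixed disc and $|\psi_{\vec v}''(\theta_{\vec v})|\asymp1$. The first coefficient is
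\[
\Psi_{p,0}(\vec v)=\frac{Z(\theta_{\vec v})}{\pi_L^2\sqrt{-2\pi\,\psi_{\vec v}''(\theta_{\vec v})}}\asymp1.
\]
Every coefficient is a universal polynomial in $(-\psi_{\vec v}''(\theta_{\vec v}))^{-1/2}$ and in the derivatives of $Z/\pi_L^2$ and $\psi_{\vec v}$ at $\theta_{\vec v}$. It is therefore holomorphic in the angle, with uniform bounds. By uniqueness of asymptotic expansions, the coefficients obtained from different $\vec v_0$ agree in all rational directions where both are defined, hence on the whole overlap. This defines the $\Psi_{p,k}$ on $\bbS^1$.

Finally, \eqref{eq:DM} follows from~\eqref{eq:main} with $N=1$ when $n/\xi_p(\vec v)$ is large, and from $G(x)\asymp\pi_L^2$ for $\|x\|\asymp L$ otherwise. \qed

\subsection{Proof of Theorem~\ref{thm:axis}}

Take $t=(1/\xi,0)$, which lies on $\partial\calW$ by symmetry. Then $\va=(KL,0)$.

(i) Fix $0\le k_0<KL$. Multiply~\eqref{eq:renewal}, with $x=0$, by $\e^{n/\xi}$, and sum over $y\in(n,k_0)+\Z\,\va^\perp$. This replaces $U(j,k)$ by $\hat U_j(0)$, which equals $1/\mathrm m(0)+O(\e^{-\varepsilon_1j})$ for $j\ge0$ by~\eqref{eq:Uhat}. The errors are bounded as in the proof of Theorem~\ref{thm:shell}. By Lemma~\ref{lem:amplitude}, the sum is $Z(0)+O(\pi_L^2\e^{-cn/\xi})$. Summing over $k_0$ gives the claim, with $Z_p=KL\,Z(0)$.

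(ii) Put $y=(n,0)$, $\bar n=s(y)$ and $s_0=i/(KL)$. We bound the probability that $0\lra y$ and that $\sfC\cap\{s=s_0\}$ has diameter at least $r$ in units of $\|\va\|\asymp\xi$, for $r$ large. It is to be compared with
\[
G(y)\asymp\pi_L^2\,(1+\bar n)^{-1/2}\e^{-n/\xi}.
\]
The event implies $\#\calA\ge r$, so~\eqref{eq:volume} settles the case $r\ge M\bar n$.

Suppose that $r<M\bar n$. If $z$ is a gate, the section has diameter at most $2(b+1)+6b|s(z)-s_0|$. So no renewal has its time within $d=cr$ of $s_0$, and we may take $d\le\bar n$. Hence, in~\eqref{eq:product}, the factor whose interval of $s$-coordinates contains $s_0$ spans a length $\ell\ge d$. If there is no renewal at all, this factor is $G^0(0,y)$, and~\eqref{eq:tail0} suffices.

Otherwise, multiply each factor by its exponential tilt, and divide the two factors $\sfA$ by $\pi_L$. By~\eqref{eq:tails}, the displacements of the long factor with span in $[\ell,\ell+1)$ have total weight $O(\e^{-c\ell})$, and there are $O(\ell)$ choices for the time at which it starts. By~\eqref{eq:Uhat} and~\eqref{eq:U}, and since $\Re\sigma(i\vartheta)\ges\vartheta^2$,
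\[
\sum_kU(j,k)\les1\qquad\text{and}\qquad\max_kU(j,k)\les(1+j)^{-1/2}.
\]
These bounds persist after convolution with the tilted and normalised $\sfA$. One of the two sides of the long factor spans a length at least $(\bar n-\ell-1)/2$. Use the second bound on that side and the first on the other. The probability is then
\[
\les\pi_L^2\,\e^{-n/\xi}\sum_{\ell\ge\lfloor d\rfloor}\ell\,\e^{-c\ell}\big(1+\max(\bar n-\ell,0)\big)^{-1/2}\les G(y)\,\e^{-cd/2},
\]
as required. \qed

\end{document}
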